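\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Tm}{\mathscr{T}}
\newcommand{\Zm}{\mathscr{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\tT}{\widetilde{\mathbf{T}}}
\newcommand{\He}{\mathsf{T}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
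\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Spherical varieties of semisimple rank one over number fields]
{The Manin--Peyre conjecture for spherical varieties\\ of semisimple rank one over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Manin--Peyre conjecture is proved, with a power saving in the error term, for every smooth projective spherical variety of semisimple rank at most one over an arbitrary number field. Neither the variety nor the group has to be split, and the variety need not be Fano. An asymptotic formula with the predicted exponents is obtained for every big line bundle, outside an explicit thin set. In particular, this settles all forms of all smooth projective spherical threefolds.
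\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a number field, $G$ a connected reductive $k$-group, and $X$ a smooth projective geometrically integral $G$-variety of positive dimension. We suppose that $X$ is spherical, that is, some Borel subgroup of $G_{\bar k}$ has an open orbit in $\bar X=X_{\bar k}$. We write $U$ for the open $G$-orbit.

Our subject is groups of semisimple rank at most one. In rank one, the derived group of $G$ is covered by the norm one group $D^1$ of a quaternion algebra $D$ over $k$, and the quotient of $\bar U$ by the connected center of $G$ has the form $\SL_2/H'$. Following \cite{BBDG1}, we distinguish
\begin{itemize}
\item \emph{the case $T$}, where $H'$ is a maximal torus;
\item \emph{the case $N$}, where $H'$ is the normalizer of such a torus;
\item \emph{the toric case}, where $G$ is a torus or $H'$ contains a maximal unipotent subgroup. Here $\bar X$ is toric. We replace $G$ by a maximal $k$-torus of $\Aut^\circ X$ if it is not a torus already, and $U$ by the open orbit of this torus.
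\end{itemize}

Manin's conjecture for toric varieties is due to Batyrev and Tschinkel \cite{BT}; for power savings see \cite{Bre,CLT}. Blomer, Br\"udern, Derenthal and Gagliardi treated split smooth Fano threefolds over $\Q$, of type $T$ in \cite{BBDG1} (along with examples of higher dimension) and of type $N$ in \cite{BBDG2}. The main theorem of the latter paper gives the leading term, for a particular anticanonical height, on one split model of each of the Mori--Mukai types II.29, III.22 and III.19. For II.29 a Zariski dense thin set has to be removed.

Very recently, Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} obtained the leading term over any number field for compactifications of solvable groups (under a normal crossings condition), of semisimple groups, and of certain spherical spaces with connected stabilizer. This includes some varieties of semisimple rank one. Their theorem has no error term, and since its exceptional set is Zariski closed, it cannot apply to the split model of II.29.

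Here we treat all varieties of semisimple rank at most one over all number fields, and we obtain the complete polynomial in $\log B$ with a power saving. There are two obstacles.

\medskip

The first is that $G$ need not have a Borel subgroup over $k$. The universal torsors are given by equations
\begin{equation}\label{eq:intro}
q(x)=\prod_i N_{E_i/k}(t_i)^{h_i},
\end{equation}
with number fields $E_i$ and a possibly anisotropic quadratic form $q$ in three or four variables. In \cite{BBDG2} a product $x_{11}x_{12}$ in $q$ is used to turn the equation into a congruence, and this is no longer possible. We use Hecke operators on the quaternion algebra instead, in the spirit of \cite{COU}. For ternary $q$ they save only a power of the square part of the right hand side. If the square part is small, however, the right hand side takes so many values that a classical mean square estimate suffices. Thus no subconvexity bound is required. The spinor exceptions known from the theory of ternary forms \cite{DSP} have to be carried along.

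\medskip

The second obstacle concerns the error term. The asymptotic formulae for boxes in \cite{BBDG1,BBDG2} save a power of the shortest side. Boxes with a short side are discarded there, although they contribute to the lower powers of $\log B$. We do not evaluate the count in such boxes. We show only that, after normalization, it is almost unchanged when the \emph{long} sides are stretched (Proposition~\ref{prop:main}). Taking finite differences then continues the height zeta function past its first pole. Counting in translated boxes in the dual of the Picard group goes back to Peyre \cite{Pe3} and is also the starting point of \cite{TTT}; compare the hyperbola method of \cite{BB}.

\medskip

To state the result, we call an adelic metric on a line bundle \emph{H\"older} if it is H\"older continuous at the archimedean places, locally constant at the others, and given by a model almost everywhere. Smooth metrics are of this kind, and so are those of \cite{BBDG1,BBDG2}. For a big line bundle $L$, let $a_L$ be the least real number such that $a_LL+K_X$ lies in the effective cone in $\Pic(X)_\R$. Let $b_L$ be the codimension of the smallest face containing this class \cite{BM}. In the case $N$ put
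\[
\Zm=\{p\in U(k):\text{the connected stabilizer of $p$ in $D^1$ is a split torus}\}.
\]
This set is thin, and it is empty if $D$ is a division algebra. In the other cases put $\Zm=\emptyset$.

\begin{theorem}\label{thm}
Let $X$ be a smooth projective spherical variety of semisimple rank at most one over a number field $k$, with $X(k)\ne\emptyset$. Let $H$ be the height attached to a H\"older metric on a big line bundle $L$.
\begin{enumerate}
\item[(a)] There are $\delta>0$ and a polynomial $\mathscr P$ of degree exactly $b_L-1$ such that
\begin{equation}\label{eq:thm}
\#\{p\in U(k)\setminus\Zm: H(p)\le B\}=B^{a_L}\mathscr P(\log B)+O(B^{a_L-\delta}).
\end{equation}
\item[(b)] If $L=-K_X$, then $a_L=1$ and $b_L=\rk\Pic X$, and the leading coefficient of $\mathscr P$ is Peyre's constant $\alpha(X)\beta(X)\,\omega_H(X(\A)^{\Br})$. The points counted equidistribute in $X(\A)^{\Br}$ with respect to the Tamagawa measure $\omega_H$.
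\item[(c)] A formula of the shape \eqref{eq:thm}, possibly with another polynomial, also holds if $\Zm$ is not removed.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor}
Let $X$ be a smooth projective threefold over a number field, with a rational point, such that $\bar X$ is spherical under some connected reductive group. Then assertions {\rm (a)} and {\rm (b)} hold for the rational points of $X$ outside a thin set.
\end{cor}

In particular, the term $o(1)$ in \cite[Theorem~1.1]{BBDG2} can be replaced by a full expansion with a power saving (Remark~\ref{rem:source}). As $L$ only has to be big, singular varieties are covered through an equivariant resolution; an example is the cubic fivefold $x_0q(x_1,x_2,x_3)=N_{E/k}(t)$ for a cubic extension $E/k$. We do not compute $\delta$, we identify the leading coefficient only for $L=-K_X$, and apart from Corollary~\ref{cor} we prove nothing in higher semisimple rank.

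\subsection*{Notation}
Fix a nontrivial character $e$ of $\A/k$, where $\A$ is the adele ring, and give each $k_v$ the self-dual measure. All $k$-vector spaces $M$ carry a fixed basis, so that $M_\A/M$ has volume one. For an idele $\tau$ of an \'etale algebra, $|\tau|$ is its modulus. We call $\tau$ \emph{positive} if in each field factor it is a positive real number, placed diagonally at the archimedean places. A finite set $S$ of places will be fixed in Section~\ref{sec:heights}. All ideals are prime to $S$, the ideal generated by $\tau$ away from $S$ is $(\tau)$, and $\Nm$ is the absolute norm. Thus $\Nm(\tau)=|\tau|_S/|\tau|$.

\part{Universal torsors, heights and measures}

\section{Cox rings and torsors}

Let $E=E_1\times\dots\times E_n$ be a product of finite extensions of $k$, and let $m(t)=\prod_iN_{E_i/k}(t_i)^{h_i}$ with integers $h_i\ge0$. We use the following data.
\begin{itemize}
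\item In the case $T$: $V=D$, a quadratic \'etale subalgebra $K\subset D$, and $\nu=N_{K/k}$.
\item In the case $N$: $V$ is the trace zero subspace of $D$, $K=k$, and $\nu(\lambda)=\lambda^2$.
\end{itemize}
Let $q=c\Nrd|_V$ with $c\in k^\times$, and put $W=V\times E$, $A=K\times E$,
\[
Y=\{(x,t)\in W:q(x)=m(t)\},\qquad
\tT=\{(\lambda,\tau)\in A^\times:\nu(\lambda)=m(\tau)\}.
\]
The group $A^\times$ acts on $W$ by $(x,t)\mapsto(x\lambda,\tau t)$, and its subgroup $\tT$ preserves $Y$. Let $\omega=\mathrm dx\,\mathrm dt/\mathrm d(q-m)$ be the Leray form. In the toric case we put $Y=W=A=E$, $\tT=E^\times$, $h_i=0$ and $\omega=\mathrm dt$. In all cases $g\in\tT$ multiplies $\omega$ by $N_{A/k}(g)$.

Write $A=\prod_bA_b$ as a product of fields. We call the corresponding summands $W_b$ of $W$ \emph{blocks}. Over $\bar k$ the space $W$ splits further into eigenspaces indexed by the homomorphisms $A\to\bar k$. The projections of a point to these are its \emph{components}. Let $\bT$ be the torus with character group $\Pic\bar X$.

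\begin{prop}\label{prop:torsor}
Every universal torsor $\pi:\Tm\to X$ is an open subset of a variety $Y$ as above, with complement of codimension at least two, such that the following holds.
\begin{enumerate}
\item[(a)] The torus $\bT$ acts through a homomorphism $\bT\to\tT$, and $\pi^{-1}(U)$ is the subset of $Y$ where $t$ is invertible.
\item[(b)] Whether a geometric point of $Y$ lies in $\Tm$ depends only on which of its components vanish.
\item[(c)] The classes $d_b\in\Pic X$ of the characters $g\mapsto N_{A_b/k}(g_b)$ are nonzero, they generate the effective cone, and $\sum_bd_b=-K_X$.
\item[(d)] In the case $N$, some $h_i$ is odd.
\end{enumerate}
\end{prop}

\begin{proof}
The ring $\bar k[\Tm]$ is the Cox ring of $\bar X$. Since $U$ is affine, $\bar X\setminus\bar U$ is a union of prime divisors; let $t_j$ be their canonical sections. In the toric case the Cox ring is the polynomial ring in the $t_j$. Otherwise it is
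\[
\bar k[x,t]\big/\big(\det x-\textstyle\prod_jt_j^{h_j}\big),
\]
where $x$ is a general (case $T$) or symmetric (case $N$) $2\times2$ matrix with the usual action of $\SL_2$. Its entries span the $\SL_2$-module generated by the canonical sections of the colors. For this see \cite{Bri,Ga} and \cite[\S10]{BBDG1}. In the case $N$, the entry $x_{11}$ is the canonical section of the color, hence a prime element. So the monomial is not a square, which will give (d).

The Galois group permutes the lines $\bar kt_j$. By Hilbert's Theorem~90 we may rescale so that it permutes the $t_j$. They are then the coordinates of an \'etale algebra $E$. The span of the entries of $x$ does not depend on the Borel subgroup, so it descends as well. Hence $\operatorname{Spec}k[\Tm]$ is a hypersurface $q(x)=m(t)$ in $V\times E$, for some $k$-space $V$.

The action of $D^1$ lifts uniquely to an action on $\Tm$ commuting with $\bT$, so the lift is defined over $k$. The $D^1$-module $V$ is isomorphic to $D$ under left multiplication, or to the trace zero subspace under conjugation, because this is true over $\bar k$. The invariant quadratic forms on these modules are the multiples of $\Nrd$. Their automorphisms are the right multiplications by $D^\times$ and the scalars, respectively, and every $k$-torus in $D^\times$ lies in some $K^\times$. This proves (a).

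Inside the spectrum of the Cox ring, $\Tm$ is the locus where the sections of a fixed very ample class do not all vanish, and its complement has codimension at least two \cite[\S1.6]{ADHL}. These sections are spanned by monomials in coordinates on the eigenspaces, and coordinates on the same eigenspace have the same degree. This gives (b). The effective cone of $X$ is generated by the Galois averages of the degrees of the generators. Finally, $-K_X$ is the character by which $\bT$ acts on $\omega$. This gives (c).
\end{proof}

In the case $N$, let $\chi_a$ denote the Hecke character of $k(\sqrt{-a/c})/k$ for $a\in k^\times$, and call $a$ \emph{split} if $\chi_a=1$. In the other cases no $a$ is called split. The connected stabilizer of $\pi(x,t)$ in the case $N$ is the norm one torus of $k[x]$, and $x^2=-m(t)/c$. Therefore the rational points of $\Tm$ above $U(k)\setminus\Zm$ form the set
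\[
Y^*=\{(x,t)\in Y(k):t\in E^\times,\ m(t)\text{ is not split}\}.
\]
Moreover $\Zm$ is the image of $U'(k)$, where $U'\to U$ is the \'etale double cover parametrizing a point together with a Borel subgroup of $D^1$ containing its connected stabilizer. On $\Tm$ this cover becomes $z^2=-m(t)/c$. By (d) it is geometrically connected, so $\Zm$ is thin.

\section{Heights and Peyre's constant}\label{sec:heights}

This section follows the approach of Salberger \cite{Sa} and Peyre \cite{Pe2}. Since $\bar X$ is rational, descent theory \cite{CTS}, \cite[\S6.1]{Sk} gives the following. Only finitely many universal torsors have adelic points, and we consider only these. The sets $\pi(\Tm(k))$ partition $X(k)$. The sets $\pi(\Tm(\A))$ have union $X(\A)^{\Br}$, and each point of this union lies in exactly $i(\bT)$ of them, where $i(\bT)$ is the order of the Tate--Shafarevich group of $\bT$.

Let $\Phi=\prod_v\Phi_v$ be a positive function on $X(\A)$, with $\Phi_v$ smooth (locally constant for finite $v$) and $\Phi_v=1$ for almost all $v$. For a fixed torsor $\Tm$ we study
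\[
\zeta_\Tm(s)=\sum_{p\in\pi(Y^*)}\Phi(p)H(p)^{-s}.
\]
Sections $\varsigma$ of $L$ are functions on $\Tm$ which transform by a character $\chi_L$ of $\bT$. The functions $H_v(y)=|\varsigma(y)|_v/\|\varsigma(\pi y)\|_v$ on $\Tm(k_v)$ do not depend on $\varsigma$. Their product satisfies $H(gy)=|\chi_L(g)|H(y)$ on $\Tm(\A)$, and on $\Tm(k)$ it is the height of $\pi(y)$.

Choose $S$ to contain the archimedean places and those above $2$, and so large that the following holds for $v\notin S$. The character $e$ and the algebras $A,D$ are unramified, $c$ is a unit, and $\Phi_v=1$. The standard lattice $\Lambda_v\subset W_v$ is the product of $\OO_{E,v}$ and the intersection of $V_v$ with a maximal order $M_2(\OO_v)\supset\OO_{K,v}$. The variety $X$ and the torsor have good reduction, Proposition~\ref{prop:torsor}(b) holds modulo $v$, and $H_v=1$ on $\Tm(\OO_v)\ne\emptyset$.

Let $r=\rk\Pic X$, let $L_v$ be the local factors of the Artin $L$-function of $\Pic\bar X$ at $1$ (with $L_v=1$ at infinity), and let $L^*$ be its leading coefficient at $1$. The Tamagawa measures on $\bT(\A)$ and on $X(\A)$ are
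\[
\mathrm dg=(L^*)^{-1}\prod_vL_v|\omega_\bT|_v,\qquad \omega_H=L^*\prod_vL_v^{-1}\omega_{H,v},
\]
where $\omega_\bT$ is an invariant form and $\omega_{H,v}$ is the measure defined by a metric on $-K_X$; see \cite{Pe1}.

For $u\in\Pic(X)_\R^\vee$, evaluating $k$-cocharacters at positive ideles defines $\exp u\in\bT(\A)$ with $|\chi(\exp u)|=e^{\langle\chi,u\rangle}$ for all $\chi\in\Pic X$. Its image in $\tT(\A)$ is positive, and $\bT(\A)=\bT(\A)^1\times\exp(\Pic(X)_\R^\vee)$. We normalize $\mathrm du$ by the lattice dual to $\Pic X$. By Ono's theorem \cite{Ono}, the compact group $[\bT]^1=\bT(k)\backslash\bT(\A)^1$ then has volume $\beta(X)/i(\bT)$, where $\beta(X)=\#H^1(k,\Pic\bar X)$.

For $v\notin S$ we have $\Tm(k_v)=\bT(k_v)\Tm(\OO_v)$, by properness and Lang's theorem. For $v\in S$ the quotient $\Tm(k_v)/\bT(k_v)$ is compact. Hence there is a function $f^\circ=\prod_v f^\circ_v\ge0$, with $f^\circ_v\in C_c^\infty(\Tm(k_v))$ and $f_v^\circ=1_{\Tm(\OO_v)}$ for $v\notin S$, such that
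\begin{equation}\label{eq:partition}
\int_{\bT(\A)}f^\circ(g^{-1}y)\dd g=1\qquad(y\in\Tm(\A)).
\end{equation}
Put $f_s=f^\circ\cdot(\Phi\circ\pi)\cdot H^{-s}$. For a function $f$ on $Y(\A)$ and $g\in\tT(\A)$, we define the normalized count
\[
\theta_f(g)=\frac1{|g|}\sum_{y\in Y^*}f(g^{-1}y),
\]
where $|g|$ is the modulus in $A_\A^\times$. We write $\int f$ for the integral with respect to $\prod_v|\omega|_v$.

\begin{lemma}\label{lem:zeta}
Let $\vartheta_s(u)=\int_{[\bT]^1}\theta_{f_s}(g\exp u)\dd g$. In the region of absolute convergence,
\begin{equation}\label{eq:zeta}
\zeta_\Tm(s)=\int_{\Pic(X)_\R^\vee}\vartheta_s(u)e^{-\langle sL+K_X,u\rangle}\dd u.
\end{equation}
If $L=-K_X$, then
\begin{equation}\label{eq:peyre}
\sum_\Tm\vol([\bT]^1)\int f_1=\beta(X)\int_{X(\A)^{\Br}}\Phi\dd\omega_H.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:partition}, we have $\Phi(\pi y)H(y)^{-s}=\int_{\bT(\A)}f_s(g^{-1}y)|\chi_L(g)|^{-s}\dd g$. Summing over $Y^*/\bT(k)$ and using Proposition~\ref{prop:torsor}(c) gives \eqref{eq:zeta}.

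If $L=-K_X$, we may use the trivialization $\omega/\omega_\bT$ of $\pi^*K_X$ to identify sections with functions. Then $|\omega|_v/H_v$ is the measure $|\omega_\bT|_v$ on the fibers of $\pi$, integrated against $\omega_{H,v}$. The convergence factors cancel, so \eqref{eq:partition} gives $\int f_1=\int_{\pi(\Tm(\A))}\Phi\dd\omega_H$. Summation over $\Tm$ produces the factor $i(\bT)$, and \eqref{eq:peyre} follows.
\end{proof}

\part{Analysis of the torsor equation}

Fix $0<\gamma\le1$. We consider functions $f=f_S\cdot\prod_{v\notin S}1_{\Tm(\OO_v)}$, where $f_S$ is a function on $\prod_{v\in S}W_v$ which is supported in a fixed compact set, is invariant under a fixed open subgroup at the finite places, and is $\gamma$-H\"older at the archimedean places. Let $\|f\|$ be its H\"older norm. For $g=(\lambda,\tau)=(g_b)\in\tT(\A)$ we put $P=2+|g|$. The goal of this part is the following result.

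\begin{prop}\label{prop:main}
Let $\eta>0$.
\begin{enumerate}
\item[(a)] We have $\theta_f(g)\ll\|f\|P^\eps$, and $\theta_f(g)=0$ unless $|g_b|\gg1$ for all $b$.
\item[(b)] There is $\delta>0$ with the following property. If $\rho$ is a positive element in a fixed compact subset of $\tT(\A)$, and $|g_b|\gg P^\eta$ for all $b$ with $\rho_b\ne1$, then
\[
\theta_f(\rho g)-\theta_f(g)\ll\|f\|P^{-\delta}.
\]
\item[(c)] We have $\theta_f(g)\to\int f$ as $P\to\infty$, uniformly subject to $|g_b|\gg P^\eta$ for all $b$.
\end{enumerate}
\end{prop}

\section{Elementary bounds}

Let $M$ be a vector space of dimension $d$ over a number field $F$. The letter $\Bc$ always denotes a fixed compact set. Let $\Psi(w)=(1+\|w_\infty\|)^{-J}1_\Bc(w_{\rm fin})$ on $M_\A$, with $J$ large and fixed. Every idele $\tau$ of $F$ is the product of an element of $F^\times$, a positive idele and an element of a fixed compact set. Hence, for all $\tau$,
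\begin{equation}\label{eq:lattice}
\sum_{0\ne w\in M}\Psi(w/\tau)\ll|\tau|^d,
\end{equation}
and $\tau\Bc$ contains no nonzero point of $M$ unless $|\tau|\gg1$.

Let $Z\ge2$. We call a function on $M_\A$ \emph{$Z$-tame} if there is a positive integer $l\ll Z^{O(1)}$ with the following properties. The function is supported where $\|w_\infty\|\le l$ and $lw_{\rm fin}$ is integral; it depends on $w_{\rm fin}$ only modulo $l$; and its derivatives of order $j\ge0$ are $O_j(l^{j+1})$. The Fourier transform of such a function $\psi$ at $\xi$ is $\ll Z^{O(1)}\Psi(l\xi)$. Poisson summation and \eqref{eq:lattice} therefore give
\begin{equation}\label{eq:poisson}
\sum_{w\in M}\psi(w_0+w/\tau)=|\tau|^d\int_{M_\A}\psi+O(Z^{O(1)}),
\end{equation}
uniformly in $w_0\in M_\A$ and $\tau$. In particular,
\begin{equation}\label{eq:E}
\EE_\tau\psi:=|\tau|^{-d}\sum_{0\ne w\in M}\psi(w/\tau)=\int_{M_\A}\psi+O(Z^{O(1)}|\tau|^{-d}).
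\end{equation}

\begin{lemma}\label{lem:divisor}
Let $F=\prod F_i$ be an \'etale $k$-algebra, let $l_i\ge1$ be integers, and let $\tau\in F_\A^\times$. There are $O(|\tau|^\eps)$ elements $t\in F^\times\cap\tau\Bc$ for which the ideal $(\prod_iN_{F_i/k}(t_i)^{l_i})$ has a prescribed value.
\end{lemma}

\begin{proof}
We may assume that $\tau$ is positive and that $|\tau_i|\gg1$ for all $i$. Then $t_i$ lies in a fixed fractional ideal, and its conjugates are $O(\tau_i)$. The divisor bound leaves $O(|\tau|^\eps)$ choices for its ideal away from $S$. The number of choices for the valuations above $S$, and then for a generator, is bounded by a power of $\log(2+|\tau|)$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $a\in k^\times$ be not split, and let $\lambda\in K_\A^\times$. Then
\[
\#\{x\in V:q(x)=a,\ x\lambda^{-1}\in\Bc\}\ll|\lambda|^{1+\eps}.
\]
In the case $N$ this holds uniformly for all conjugates of $\Bc$ under $D_\A^\times$. Consequently,
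\begin{equation}\label{eq:upper}
\#(Y^*\cap g\Bc)\ll|g|^{1+\eps}\qquad\text{for all }g\in A_\A^\times.
\end{equation}
\end{lemma}

\begin{proof}
In the case $T$, the set is empty unless $\lambda$ has modulus $\gg1$ in each factor of $K$. Write $D=K\oplus jK$, so that $q=c_1\nu(x_1)+c_2\nu(x_2)$. One of the two norms is nonzero. Fix the other variable in $O(|\lambda|)$ ways and apply Lemma~\ref{lem:divisor}.

In the case $N$ we may assume that $|\lambda|\gg1$, since $a\in\lambda^2q(\Bc)$. Choose a quadratic \'etale subalgebra $K'\subset D$, split if $D$ is split. Then $V\cong k\oplus K'$ with $q=c_1x_1^2+c_2N_{K'/k}(x_2)$. By reduction theory, $D_\A^\times$ is the product of $D^\times$, $K'^\times_\A$ and a compact set. Conjugation by $K'^\times_\A$ fixes $x_1$ and multiplies $x_2$ by an idele of modulus one. Fix $x_1$ in $O(|\lambda|)$ ways. If $a\ne c_1x_1^2$, apply Lemma~\ref{lem:divisor}. Otherwise $K'$ is a field because $a$ is not split, and so $x_2=0$.

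Summing over $t$ by \eqref{eq:lattice} gives \eqref{eq:upper}.
\end{proof}

Every block of a point of $Y^*$ is nonzero, so Proposition~\ref{prop:main}(a) follows.

\section{Local densities and character sums}\label{sec:local}

In this section and the next we exclude the toric case and put $d=\dim V\in\{3,4\}$. Let $\phi=\prod_v\phi_v$ be a $Z$-tame function on $V_\A$ with support in a fixed compact set. We assume that $\phi_v$ is the characteristic function of the standard lattice for $v\notin S$, and that it belongs to a fixed finite set for finite $v\in S$. For $a\in k$ and $\lambda\in K_\A^\times$ put
\[
r(a)=\sum_{q(x)=a}\phi(x\lambda^{-1}),\qquad R=|\lambda|,\qquad a'=a/\nu(\lambda).
\]
We assume that $R$ is large. Except in Lemma~\ref{lem:meansquare}, we also assume that
\begin{equation}\label{eq:size}
Z^{-O(1)}\ll|a'|_v\ll1\qquad(v\in S).
\end{equation}
Then the ideal $\fa=(a')$ has norm $\ll|\nu(\lambda)|\le R^2$.

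For $\beta\in\A$ let $\tilde\beta$ be the idele with $\tilde\beta_v=\beta_v$ if $|\beta_v|_v>1$, and $\tilde\beta_v=1$ otherwise. Put $\hgt\beta=|\tilde\beta|$. The function $\hgt^{-s}$ is integrable on $\A$ for $s>2$, and on $\prod_{v\in S}k_v$ for $s>1$. We take Fourier transforms on $V$ with respect to the bilinear form of $q$.

\begin{lemma}\label{lem:gauss}
The function $\phi_\beta=\phi\cdot e(\beta q)$ satisfies $\widehat{\phi_\beta}(\xi)\ll Z^{O(1)}(\hgt\beta)^{-d/2}\Psi(\xi/\tilde\beta)$.
\end{lemma}

\begin{proof}
This is a local matter. If $|\beta|_v\le1$, then $\phi_ve_v(\beta q)$ obeys the same bounds as $\phi_v$. If $|\beta|_v>1$, the Fourier transform of $e_v(\beta q)$ is $|\beta|_v^{-d/2}e_v(-q/\beta)$ times a factor of constant modulus \cite{We1}. Up to such a factor, the local transform at $\xi$ is thus $|\beta|_v^{-d/2}$ times the transform of $\widehat{\phi_v}\,e_v(-q/\beta)$ at $\pm\xi/\beta$, and here $1/\beta$ is bounded. For $v\notin S$ the factor has modulus one, and the functions to be transformed are the characteristic function of the standard lattice.
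\end{proof}

Let $I(\beta)=\widehat{\phi_\beta}(0)=\prod_vI_v(\beta_v)$. The local density
\[
\sigma_v(z)=\int_{k_v}I_v(\beta)e_v(-\beta z)\dd\beta
\]
is bounded, and for $z\ne0$ it is the integral of $\phi_v$ over $q=z$ with respect to the Leray form. For $v=\fp\notin S$ let $\sigma_v^{(j)}(z)$ be the part of the integral where $\hgt\beta=\Nm\fp^j$. All these parts vanish if $z\notin\OO_v$. For $z\in\OO_v$ we have
\begin{equation}\label{eq:shell}
\sigma_v^{(0)}(z)=1,\qquad|\sigma_v^{(j)}(z)|\le\Nm\fp^{-j/2}.
\end{equation}
If $z$ is a unit, Hensel's lemma and a count of points modulo $\fp$ give
\begin{equation}\label{eq:unit}
\sigma_v^{(j)}(z)=0\quad(j\ge2),\qquad
\sigma_v^{(1)}(z)=\begin{cases}-\Nm\fp^{-2}&\text{in the case $T$,}\\ \big(\frac{-z/c}{\fp}\big)\Nm\fp^{-1}&\text{in the case $N$.}\end{cases}
\end{equation}
In the case $T$ put $\sigma(a')=\prod_v\sigma_v(a')$. In the case $N$, for $a$ not split, put
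\[
\sigma(a')=L^S(1,\chi_a)\prod_{v\in S}\sigma_v(a')\prod_{\fp\notin S}\Big(1-\frac{\chi_a(\fp)}{\Nm\fp}\Big)\sigma_\fp(a').
\]

For $Q\ge2$ let $\fM$ be the set of $\beta\in\A$ whose parts $\beta_S$ at $S$ and $\beta^S$ outside $S$ both have $\hgt\le Q$. For $z\in\A$ put
\begin{equation}\label{eq:sigmaQ}
\sigma_Q(z)=\int_\fM I(\beta)e(-\beta z)\dd\beta=\sigma_{S,Q}(z)\sum_{\Nm\fq\le Q}\sigma(\fq;z),
\end{equation}
where $\sigma(\fq;z)=\prod_{v\notin S}\sigma_v^{(v(\fq))}(z)$ and $\sigma_{S,Q}$ is the integral over $\beta_S$. By Lemma~\ref{lem:gauss},
\begin{equation}\label{eq:sigmaS}
\sigma_{S,Q}(z)=\prod_{v\in S}\sigma_v(z)+O(Z^{O(1)}Q^{-1/3}).
\end{equation}

\begin{lemma}\label{lem:truncate}
We have $\sigma_Q(a')\ll Z^{O(1)}(QR)^\eps$. For fixed $0<\delta<1/4$ we have
\[
\sigma(a')-\sigma_Q(a')\ll Z^{O(1)}R^\eps Q^{-\delta/2},
\]
provided, in the case $N$, that $\sum_{\Nm\fn\le M}\chi_a(\fn)\ll M^{1-\delta}$ for all $M\ge Q^{1/2}$.
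\end{lemma}

\begin{proof}
We may assume that $\fa$ is integral. In the case $T$, \eqref{eq:shell} and \eqref{eq:unit} give $\sum_\fq|\sigma(\fq;a')|\Nm\fq^{1/3}\ll\Nm\fa^\eps$, and we conclude by \eqref{eq:sigmaS}.

In the case $N$, they show that $\sigma(\cdot\,;a')$ is the Dirichlet convolution of $\chi_a(\fn)/\Nm\fn$ with a function $w$ satisfying $\sum_\fq|w(\fq)|\Nm\fq^{1/3}\ll\Nm\fa^\eps$. Thus the sum in \eqref{eq:sigmaQ} is
\[
\sum_\fq w(\fq)\sum_{\Nm\fn\le Q/\Nm\fq}\frac{\chi_a(\fn)}{\Nm\fn}.
\]
The inner sum is always $O(\log Q)$. Under the hypothesis on $\chi_a$, it is $L^S(1,\chi_a)+O(Q^{-\delta/2})$ for $\Nm\fq\le Q^{1/2}$. Since $\sum_{\Nm\fq>Q^{1/2}}|w(\fq)|\ll R^\eps Q^{-1/6}$, both claims follow.
\end{proof}

The hypothesis on $\chi_a$ is rarely violated. This follows from the familiar device of applying the large sieve to a high power of a short sum.

\begin{lemma}\label{lem:sieve}
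Let $\kappa,C>0$. There is $\delta>0$ such that all but $O(P^\kappa)$ quadratic Hecke characters $\chi$ with conductor of norm at most $P^C$ satisfy $\sum_{\Nm\fn\le M}\chi(\fn)\ll M^{1-\delta}$ for all $M\ge P^\kappa$.
\end{lemma}

\begin{proof}
There is $c_0>0$ such that the sum of a nonprincipal ray class character modulo $\ff$ over ideals of norm at most $M$ is $\ll\Nm\ff^{O(1)}M^{1-c_0}$ \cite{La}. If $C'$ is large, this proves the claim for $M\ge P^{C'}$. Our family has $P^{O(1)}$ members, so by duality it also gives
\[
\sum_\chi\Big|\sum_{\Nm\fn\le M}z_\fn\chi(\fn)\Big|^2\ll M\sum_\fn|z_\fn|^2\qquad(M\ge P^{C'}).
\]
For $P^\kappa\le M\le P^{C'}$ choose $l\ll1$ with $P^{C'}\le M^l\le P^{2C'}$. Then $\sum_\chi|\sum_{\Nm\fn\le M}\chi(\fn)|^{2l}\ll M^{2l}P^\eps$. Hence the character sum exceeds $M^{1-\delta}$ for only $O(P^{4C'\delta+\eps})$ characters. We apply this along a geometric progression of ratio $1+P^{-C'\delta}$. Between neighboring terms the sum changes by $O(M^{1-\delta})$ if $\delta$ is small. Altogether there are $O(P^{6C'\delta})$ exceptions.
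\end{proof}

\section{Asymptotic formulae for quadratic forms}

\subsection{Hecke operators}
Let $\mathbf G$ be $D^\times$ or its quotient $PD^\times$ by the center. Fix a compact open subgroup $\mathcal K$ of $\mathbf G(\A_{\rm fin})$ which is the standard one outside $S$. For a right $\mathcal K$-invariant function $F$ on $\mathbf G(k)\backslash\mathbf G(\A)$ put $\He_\fn F(g)=\sum_lF(gg_l)$. Here the $g_l$ represent, outside $S$, the integral matrices with determinant ideal $\fn$ modulo right multiplication by invertible ones. Let
\[
\Pi F(g)=\int_{D^1(k)\backslash D^1(\A)}F(g'g)\dd g'
\]
with the probability measure.

\begin{lemma}\label{lem:hecke}
There is $j_0$ with the following property. If $F$ is smooth and bounded, and its derivatives of order at most $j_0$ have $L^2$-norm at most $M$, then
\[
\He_\fn F(1)=\Pi\He_\fn F(1)+O(M\,\Nm\fn^{3/4+\eps}).
\]
\end{lemma}

\begin{proof}
The operator $\Pi$ is the orthogonal projection onto the part of the spectrum formed by characters. The rest consists of unitary Eisenstein series, which are tempered, and of representations that correspond to cuspidal ones on $\mathrm{GL}_2$ \cite{JL}. The Satake parameters of the latter at $\fp$ are at most $\Nm\fp^{1/4}$ in modulus \cite{GJ}. So $(1-\Pi)\He_\fn$ has norm $O(\Nm\fn^{3/4+\eps})$. It commutes with derivatives, and we apply Sobolev's inequality near the identity.
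\end{proof}

\subsection{Four variables}
In the case $T$, put $\Omega=1$ if $K$ is a field. If $K=k\times k$, write $\lambda=(\lambda_1,\lambda_2)$, numbered such that $\Omega:=|\lambda_2/\lambda_1|\ge1$.

\begin{lemma}\label{lem:balanced}
We have $r(a)=R\sigma(a')+O((Z\Omega)^{O(1)}R^{3/4+\eps})$.
\end{lemma}

\begin{proof}
We may assume that $\fa$ is integral. Let $\upsilon$ be the function on $\A^\times$ which is the characteristic function of the units at each finite place and a smooth bump at infinity, such that $\upsilon(1)=1$ and $\upsilon$ vanishes on $k^\times\setminus\{1\}$. On $D_\A^\times$ put
\[
\varphi(x)=\phi(x)\upsilon(q(x)/a'),\qquad F(g)=\sum_{x\in D^\times}\varphi(g^{-1}x\lambda^{-1}).
\]
For $g\in D^1(\A)$ we have $F(g)=\sum_{q(x)=a}\phi(g^{-1}x\lambda^{-1})$. Thus $F(1)=r(a)$. Since $D^1$ has Tamagawa number one \cite{We2}, unfolding and the Hasse--Minkowski theorem give $\Pi F(1)=R\sigma(a')$.

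Let $\varphi_0$ agree with $\varphi$ at $S$ and be the characteristic function of $\mathcal K$ outside $S$, and let $F_0$ be the corresponding sum. Then $F=\He_\fa F_0$. By \eqref{eq:size}, the support $\mathscr S$ of $\varphi_0$ and its inverse consist of elements that are integral outside $S$ and of size $Z^{O(1)}$ at $S$. Hence $\|F_0\|_1\ll Z^{O(1)}$.

If $x_1$ and $x_2$ both contribute to $F_0(g)$, then $\lambda x_1^{-1}x_2\lambda^{-1}\in\mathscr S^{-1}\mathscr S$. Conjugation by $\lambda$ fixes $K$ and multiplies $jK$ by $\bar\lambda/\lambda$. So \eqref{eq:lattice} gives $\|F_0\|_\infty\ll(Z\Omega)^{O(1)}$. The same bounds hold for derivatives. Since $\Nm\fa\ll R$, Lemma~\ref{lem:hecke} completes the proof.
\end{proof}

For large $\Omega$ we argue differently. Identify $D$ with $M_2(k)$ and $K$ with the diagonal matrices, and let $x_1,x_2$ be the columns of $x$. Then $q(x_1,x_2)$ is bilinear. Put
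\[
I(\beta;y)=\int_{\A^2}\phi(y,x_2)e(\beta q(y,x_2))\dd x_2.
\]

\begin{lemma}\label{lem:lopsided}
If $K=k\times k$, then
\[
\frac{r(a)}R=\int_\fM\EE_{\lambda_1}\big(I(\beta;\cdot)\big)e(-\beta a')\dd\beta+O\big(Z^{O(1)}(\Omega^{-1}+R^\eps Q^{-1/2})\big).
\]
\end{lemma}

\begin{proof}
Fix $x_1\ne0$ and put $y=x_1/\lambda_1$. The solutions $x_2$ form a line, and they contribute $\sum_{z\in k}\phi(y,w+zy\lambda_1/\lambda_2)$ for some $w$ with $q(y,w)=a'$. Write $y$ as an idele times a column $y'$ of an element of the standard maximal compact subgroup of $\mathrm{GL}_2(\A)$. Then $z\mapsto\phi(y,w+zy')$ is a translate of a $Z$-tame function. By \eqref{eq:poisson} and Fourier inversion, the contribution of $x_1$ is, up to $O(Z^{O(1)})$,
\[
\Omega\int_\A\phi(y,w+zy)\dd z=\Omega\int_\A I(\beta;y)e(-\beta a')\dd\beta.
\]
There are $O(|\lambda_1|^2)=O(R/\Omega)$ relevant $x_1$, so it remains to truncate the integral.

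We have $I(\beta;y)\ll Z^{O(1)}\Psi(\tilde\beta y)$, and hence $\EE_{\lambda_1}|I(\beta;\cdot)|\ll Z^{O(1)}(\hgt\beta)^{-2}$ by \eqref{eq:lattice}. Moreover $I(\beta;y)$ depends on $\beta^S$ only through its denominator $\fq$. The integral of $e(-\beta^Sa')$ over all $\beta^S$ with this denominator vanishes unless $\fa$ is integral. In that case it is a Ramanujan sum, bounded by $\Nm\gcd(\fq,\fa)$. Finally,
\[
\sum_\fq\frac{\Nm\gcd(\fq,\fa)}{\Nm\fq^2}\int_{\max(\Nm\fq,\,\hgt\beta_S)>Q}\frac{\mathrm d\beta_S}{(\hgt\beta_S)^2}\ll R^\eps Q^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Three variables}
We turn to the case $N$ and take $\mathbf G=PD^\times$, with $\mathcal K$ so small that it fixes $\phi$. Let $\Xi$ be the finite set of Hecke characters $\xi$ with $\xi^2=1$ such that $\xi\circ\Nrd$ is trivial on $\mathcal K$. The functions $\xi\circ\Nrd$ form an orthonormal basis of the $\mathcal K$-invariant functions in the image of $\Pi$, for the probability measure. For $a$ not split, put
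\[
F_{a,\lambda}(g)=\sum_{q(x)=a}\phi(g^{-1}xg/\lambda),\qquad
J_\xi(a,\lambda)=|\lambda|^{-1}\langle F_{a,\lambda},\xi\circ\Nrd\rangle.
\]
Note that $J_\xi(az^2,\lambda z)=J_\xi(a,\lambda)$ for $z\in k^\times$.

\begin{lemma}\label{lem:square}
Suppose that $a$ is not split and that $\fa=\fd\fm^2$, with $\fm$ integral and $\fd$ integral and squarefree. Let $\varpi$ be an idele with $\varpi_S=1$ and $(\varpi)=\fm$. Then
\[
\frac{r(a)}R=\sum_{\xi\in\Xi}\xi(\varpi)J_\xi(a,\lambda\varpi)\sum_{\fe\ff\mid\fm}\frac{\mu(\fe)\chi_a(\fe)\xi(\fe)}{\Nm(\fe\ff)}+O(Z^{O(1)}R^\eps\Nm\fm^{-1/4}).
\]
If $\chi_a\notin\Xi$, the main term equals $\sigma(a')$.
\end{lemma}

\begin{proof}
We start from the classical relation
\begin{equation}\label{eq:tree}
F_{a,\lambda}=\sum_{\fe\mid\fm}\mu(\fe)\chi_a(\fe)\He_{\fm/\fe}F_{a,\lambda\varpi},
\end{equation}
which can be checked on the tree of maximal orders of $D_\fp$. Let $\fp^j\,\|\,\fm$ with $j\ge1$, let $q(x)=a$, and put $y=x/(\lambda\varpi)_\fp$. Then $q(y)$ has valuation $0$ or $1$. The orders containing $y$ form a subtree $\Gamma$, which is a vertex, an edge or a line according as $\chi_a(\fp)=-1,0,1$. Those containing $\varpi_\fp y$ are the vertices within distance $j$ of $\Gamma$. Seen from a vertex at distance $i$ from $\Gamma$, the vertices of $\Gamma$ have the distances
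\[
i,\qquad\text{or}\quad i,\ i+1,\qquad\text{or}\quad i,\ i+1,\ i+1,\ i+2,\ i+2,\ \dots
\]
The operator $\He_{\fp^j}$ sums over the vertices at distance $j,j-2,\dots$. In each of the three cases, $(\He_{\fp^j}-\chi_a(\fp)\He_{\fp^{j-1}})1_\Gamma$ therefore takes the value $1$ if $i\le j$, and $0$ otherwise. This proves \eqref{eq:tree}.

By Lemma~\ref{lem:upper}, $F_{a,\lambda\varpi}$ and its derivatives of bounded order are $\ll Z^{O(1)}(R/\Nm\fm)^{1+\eps}$ everywhere. The eigenvalue of $\He_\fn$ on $\xi\circ\Nrd$ is $\xi(\fn)\sum_{\ff\mid\fn}\Nm(\fn/\ff)$. The first claim now follows from Lemma~\ref{lem:hecke}.

The main term is $R^{-1}\Pi F_{a,\lambda}(1)=\sum_\xi J_\xi(a,\lambda)$. By Witt's theorem, $\mathbf G$ is transitive on the points of $q=a$ over $k$ and over each $k_v$. On unfolding, $J_\xi(a,\lambda)$ contains the integral of $\xi\circ\Nrd$ over the adelic quotient of the stabilizer $k[x]^\times/k^\times$. This vanishes unless $\xi\in\{1,\chi_a\}$. Both $\mathbf G$ and the stabilizer have Tamagawa number $2$ \cite{We2}. Together with the Hasse--Minkowski theorem, this gives Siegel's formula $J_1(a,\lambda)=\sigma(a')$.
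\end{proof}

\begin{lemma}\label{lem:meansquare}
For $Q\le R^{1/4}$ we have $\sum_{a\in k}|r(a)-R\sigma_Q(a')|^2\ll Z^{O(1)}R^4Q^{-1/2}$.
\end{lemma}

\begin{proof}
The numbers $r(a)$ and $R\sigma_Q(a')$ are the Fourier coefficients of the functions
\[
\Sigma(\alpha)=\sum_{x\in V}\phi(x/\lambda)e(\alpha q(x)),\qquad
\Sigma_Q(\alpha)=R^3\sum_{z\in k}(1_\fM I)(\lambda^2(\alpha-z))
\]
on $\A/k$. Given $\alpha$, the box principle provides $(z_1,z_2)\in k^2\setminus\{0\}$ with $z_1\in\lambda\Bc$ and $z_1\alpha-z_2\in\lambda^{-1}\Bc$. As $R$ is large, $z_1\ne0$. For $\beta=\lambda^2(\alpha-z_2/z_1)$ the product formula gives
\[
\hgt\beta=\prod_v\max\big(|z_1|_v,|\lambda^2(z_1\alpha-z_2)|_v\big)\ll R.
\]
Poisson summation, Lemma~\ref{lem:gauss} and \eqref{eq:lattice} yield
\[
\Sigma(\alpha)=R^3\sum_{\xi\in V}\widehat{\phi_\beta}(\lambda\xi)=R^3I(\beta)+O(Z^{O(1)}R^{3/2}).
\]
If $\beta'=\lambda^2(\alpha-z)$ with $z\ne z_2/z_1$, then $R^2=|\beta-\beta'|\ll\hgt\beta\,\hgt\beta'$. Hence $\hgt\beta'\gg R$ and $\beta'\notin\fM$. Thus $\Sigma_Q(\alpha)=R^3(1_\fM I)(\beta)$, and
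\[
\int_{\A/k}|\Sigma-\Sigma_Q|^2\ll Z^{O(1)}\Big(R^3+R^4\int_{\hgt\beta>Q}\frac{\mathrm d\beta}{(\hgt\beta)^3}\Big)\ll Z^{O(1)}R^4Q^{-1/2}.
\]
We conclude by Parseval's identity.
\end{proof}

\section{Stretching the long variables}

\subsection{Elementary functions}
We call $F(x,t)=\phi(x\lambda_0^{-1})\psi(t)$ \emph{$Z$-elementary} if the following holds for some integral ideal $\fg=(\fg_K,\fg_E)$ of $A$ with $\Nm\fg\le Z$.
\begin{itemize}
\item The function $\phi$ is as in Section~\ref{sec:local}, and the idele $\lambda_0$ generates $\fg_K$ and is $1$ at $S$.
\item The function $\psi$ is $Z$-tame and supported in a fixed compact set. It is the product of a function $\psi_S$ at $S$ and the characteristic function of $\fg_E$ outside $S$. It vanishes unless $|t|_w\ge1/Z$ for all places $w$ of $E$ above $S$.
\end{itemize}
In the toric case $\phi$ and $\lambda_0$ are absent.

\begin{lemma}\label{lem:average}
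In the cases $T$ and $N$, we have $\vol Y(\OO_\fp)=1+O(\Nm\fp^{-3/2})$, and for $Z$-elementary $F$,
\[
|\lambda_0|\int_{E_\A}\psi(t)\sigma_Q\big(m(t)/\nu(\lambda_0)\big)\dd t=\int F+O(Z^{O(1)}Q^{-1/3}).
\]
\end{lemma}

\begin{proof}
For $v=\fp\notin S$ put $s_v(j)=|\lambda_0|_v\int\psi_v(t)\sigma_v^{(j)}(m(t)/\nu(\lambda_0))\dd t$. The local factor of $\int F$ is $\sum_js_v(j)$, and $|s_v(j)|\le\Nm\fp^{-j/2}$.

If $\fp$ does not lie below $\fg$, then $s_v(0)=1$ and $s_v(j)\ll\Nm\fp^{-1-j/2}$ for $j\ge1$. Indeed, the nonunits $t$ have measure $O(1/\Nm\fp)$, and on the units we use \eqref{eq:unit}. In the case $N$ the quadratic symbol has mean zero there, because some $h_i$ is odd and the norm from $E_i$ is surjective on units.

Therefore $\sum_\fq\Nm\fq^{1/3}\prod_v|s_v(v(\fq))|\ll Z^{O(1)}$. The lemma follows from \eqref{eq:sigmaQ} and \eqref{eq:sigmaS}.
\end{proof}

\begin{lemma}\label{lem:approx}
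There is $\gamma'>0$ with the following property. For $\|f\|\le1$ and $Z\ge2$ there is a linear combination $f_Z$ of $Z^{O(1)}$ functions, each $Z$-elementary and with coefficient $O(Z)$, such that
\[
\theta_f(g)-\theta_{f_Z}(g)\ll P^\eps Z^{-\gamma'}
\]
for all $g$, and $\int f_Z\to\int f$ as $Z\to\infty$.
\end{lemma}

\begin{proof}
Take a smooth product partition of unity of mesh $1/Z$ at the archimedean places, and cosets of a fixed lattice at the finite places of $S$. Replace $f_S$ by a constant on each piece. Multiply by a cutoff which is $0$ if some $|t|_w<1/Z$, and $1$ if all $|t|_w\ge2/Z$. The resulting function $\tilde f_S$ is bounded, and it differs from $f_S$ by $O(Z^{-\gamma})$ unless some $|t|_w<2/Z$. By \eqref{eq:upper}, this changes $\theta_f(g)$ by $O(P^\eps Z^{-\gamma})$.

By Proposition~\ref{prop:torsor}(b), whether $y\in Y(\OO_v)$ lies in $\Tm(\OO_v)$ depends only on the set of primes $\mathfrak P$ of $A$ above $v$ with $y\in\mathfrak P\Lambda_v$. Inclusion--exclusion gives
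\[
\prod_{v\notin S}1_{\Tm(\OO_v)}=\sum_\fg\mu^*(\fg)\prod_{v\notin S}1_{\fg\Lambda_v}
\]
on $g^{-1}Y^*$, where $\mu^*$ is supported on squarefree ideals and is a product of bounded local factors. Since $Y\setminus\Tm$ contains no divisor, $\mu^*(\mathfrak P)=0$ for primes $\mathfrak P$ of $E$ of degree one over $k$. We define $f_Z$ as $\tilde f_S$ times the sum over $\Nm\fg\le Z$.

Suppose that $\mu^*(\fg)\ne0$, and let $\fn$ be the product of the primes of $k$ below $\fg$. If a prime above $\fp$ divides $\fg_K$, then $\fp\mid q(x)=m(t)$ on $Y\cap\fg\Lambda$, so $t$ is also divisible by a prime above $\fp$. Hence $Y\cap\fg\Lambda$ is covered by $O(\Nm\fn^\eps)$ lattices $\fg'\Lambda$ with $\Nm\fg'\ge\Nm\fn^2$. By \eqref{eq:upper}, the terms with $\Nm\fg>Z$ contribute
\[
\ll P^\eps\sum_{\Nm\fn>Z^{1/\dim A}}\Nm\fn^{-2+\eps}\ll P^\eps Z^{-1/(2\dim A)}.
\]

The local densities are bounded, uniformly outside $S$. So $Y(k_v)\cap\fg'\Lambda_v$ has volume $O([\Lambda_v:\fg'\Lambda_v]^{-1})$, and the same covering shows that the sum over $\fg$ of the volumes converges absolutely. At $S$ we use dominated convergence. Thus $\int f_Z\to\int f$.
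\end{proof}

Now fix $\eta>0$. We may assume that $P$ is large and that $|g_b|\gg1$ for all $b$. A block is \emph{long} if $|g_b|\gg P^\eta$. Put $Q=P^\kappa$, with $\kappa>0$ sufficiently small in terms of $\eta$. A quantity is \emph{negligible} if, for some fixed $\delta>0$, it is $O(P^{-\delta})$ whenever $Z\le P^\delta$.

Apply Lemma~\ref{lem:approx} with $Z$ a sufficiently small power of $P$. For Proposition~\ref{prop:main} it then suffices to show, for $Z$-elementary $F$, that $\theta_F(\rho g)-\theta_F(g)$ is negligible in the situation of (b), and that $\theta_F(g)-\int F$ is negligible in the situation of (c). In the toric case both claims follow from \eqref{eq:E}. Otherwise
\begin{equation}\label{eq:thetaF}
\theta_F(g)=\frac{|\lambda_0|}{|\tau|}\sum_{\substack{t\in E^\times\\ m(t)\text{ not split}}}\psi(t/\tau)\frac{r(m(t))}R,
\end{equation}
where $r$ and $R$ are formed with the idele $\lambda\lambda_0$. For $a=m(t)$ we have $a'=m(t/\tau)/\nu(\lambda_0)$, and \eqref{eq:size} holds on the support of $\psi$.

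\subsection{A model for the count}
Let $g'=(\lambda\lambda_0,\tau)$, and let $\EE_{g'}$ be the product over all blocks of the operators $\EE_{g'_b}$ from \eqref{eq:E}. Define
\[
\theta_F^\flat(g)=|\lambda_0|\int_\fM\EE_{g'}(F_\beta)\dd\beta,\qquad
F_\beta(x,t)=\phi(x)\psi(t)\,e\big(\beta q(x)-\beta m(t)/\nu(\lambda_0)\big).
\]
For $\beta\in\fM$ the function $F_\beta$ is $QZ$-tame, and $\vol\fM\ll Q^{O(1)}$. By \eqref{eq:lattice} and \eqref{eq:E}:
\begin{equation}\label{eq:replace}
\text{if $|g'_b|\gg P^{\eta/3}$, then replacing $\EE_{g'_b}$ by the integral changes $\theta^\flat_F(g)$ negligibly.}
\end{equation}
If we make this replacement for all blocks of $V$, we obtain
\begin{equation}\label{eq:model}
\frac{|\lambda_0|}{|\tau|}\sum_{t\in E^\times}\psi(t/\tau)\,\sigma_Q\big(m(t/\tau)/\nu(\lambda_0)\big).
\end{equation}

\begin{lemma}\label{lem:model}
In the case $T$, suppose that $|\lambda|\gg P^\eta$. In the case $N$, suppose that some $E_i$ with odd $h_i$ is long. Then $\theta_F(g)-\theta_F^\flat(g)$ is negligible.
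\end{lemma}

\begin{proof}
Consider the case $T$, with $\Omega$ formed from $\lambda\lambda_0$. If $\Omega\le Q$, then \eqref{eq:replace} applies to all blocks of $V$, and we compare \eqref{eq:thetaF} with \eqref{eq:model} by Lemmas~\ref{lem:balanced} and~\ref{lem:truncate}. If $\Omega>Q$, then \eqref{eq:replace} applies to the longer column, and we use Lemma~\ref{lem:lopsided}.

In the case $N$ we have $|\lambda|^2=\prod_j|\tau_j|^{h_j}\gg P^\eta$. So we must again compare \eqref{eq:thetaF} with \eqref{eq:model}.

We first bound the contribution of a single character. Fix $\chi_{m(t)}$ and the $t_j$ with $j\ne i$. As $h_i$ is odd, the integral ideal $(N_{E_i/k}(t_i/\tau_i))$ then has a prescribed squarefree part. Its norm is $O(|\tau_i|)$, so Lemma~\ref{lem:divisor} leaves $O(|\tau_i|^{1/2+\eps})$ choices for $t_i$. By Lemmas~\ref{lem:upper} and~\ref{lem:truncate}, any set of $O(P^{\eta/4})$ characters therefore contributes negligibly to both sums. In particular we may omit the split values from \eqref{eq:model}.

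Let $\kappa'>0$ be small in terms of $\kappa$. Suppose first that $|\tau_j|\ge P^{\kappa'}$ for some $j$ with $h_j\ge2$. Terms with nonintegral $\fa$ vanish in both sums. In the others, write $\fa=\fd\fm^2$ with $\fd$ squarefree. The ideal $(N_{E_j/k}(t_j/\tau_j))$ divides $\fm\fg_K$, and its norm is $|\tau_j|\,|t_j/\tau_j|_S$. Hence
\begin{equation}\label{eq:mlarge}
\Nm\fm\gg Z^{-O(1)}|\tau_j|.
\end{equation}
The conductor of $\chi_a$ has norm $P^{O(1)}$. We discard the characters in $\Xi$ and the exceptions of Lemma~\ref{lem:sieve}, applied with $\kappa/2$. For each remaining $t$, the difference $r(a)/R-\sigma_Q(a')$ is negligible by Lemmas~\ref{lem:square} and~\ref{lem:truncate}.

Suppose now that there is no such $j$. Let $t'$ and $\tau'$ consist of the coordinates with $h_j>0$. Then $R^2\ll|\tau'|P^{O(\kappa')}$, and by Lemma~\ref{lem:divisor} each value $a$ arises from $O(P^\eps)$ tuples $t'$. Cauchy's inequality and Lemma~\ref{lem:meansquare} give
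\[
\frac1{|\tau'|}\sum_{t'}\Big|\frac{r(a)}R-\sigma_Q(a')\Big|\ll\frac{Z^{O(1)}P^\eps R}{|\tau'|^{1/2}Q^{1/4}}\ll Z^{O(1)}P^{O(\kappa')}Q^{-1/4},
\]
where $t'/\tau'$ runs through the projection of the support of $\psi$. This is negligible.
\end{proof}

\subsection{Even exponents}
If all long variables have even exponents, the spinor terms in Lemma~\ref{lem:square} cannot be discarded. They share the required invariance, however.

\begin{lemma}\label{lem:even}
In the case $N$, suppose that $h_i\ge2$ is even, that $E_i$ is long, and that $\rho$ is trivial outside $K$ and $E_i$. Then $\theta_F(\rho g)-\theta_F(g)$ is negligible.
\end{lemma}

\begin{proof}
Fix the $t_j$ with $j\ne i$ in \eqref{eq:thetaF}. Write $y(\cdot)=N_{E_i/k}(\cdot)^{h_i/2}$, $s=t_i/\tau_i$ and $a=m(t)=a_0y(t_i)^2$. Then $\chi_a=\chi_{a_0}$, and we may assume that $a_0$ is not split.

The idele $\lambda^*=\lambda\lambda_0/y(\tau_i)$ does not change when $g$ is replaced by $\rho g$. Write $(a_0/\lambda^{*2})=\fd\fm_0^2$ with $\fd$ integral and squarefree. The denominator of $\fm_0$ divides $\fg_K$. Let $\varpi_0$ be an idele that generates $\fm_0$ and is $1$ at $S$. In Lemma~\ref{lem:square} we may take
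\[
\fm=\fm_0\cdot(y(s)),\qquad\varpi=\varpi_0\,y(s)/y(s_S).
\]
Since $y(t_i)\in k^\times$ and $\xi^2=1$, we obtain
\[
\xi(\varpi)J_\xi(a,\lambda\lambda_0\varpi)=\xi\big(\varpi_0y(\tau_i)y(s_S)\big)\,J_\xi\big(a_0,\lambda^*\varpi_0/y(s_S)\big)=:G_\xi(s_S).
\]
Positive ideles are squares, so $G_\xi$ is the same function for $g$ and for $\rho g$. It is invariant under a fixed open group of units at the finite places of $S$. Logarithmic derivatives at infinity lead to expressions of the same shape, with $\phi$ replaced by derivatives of $\phi$. By Lemma~\ref{lem:upper} and the support condition on $\psi$, the product $P^{-\eps}\psi G_\xi$ is therefore a $Z$-tame function of $s$.

The error term of Lemma~\ref{lem:square} is negligible by \eqref{eq:mlarge}. Restricting the inner sum in that lemma to $\Nm(\fe\ff)\le Q$ costs $O(Z^{O(1)}P^\eps/Q)$. Hence, up to a negligible error,
\[
\frac{r(a)}R=\sum_{\xi\in\Xi}\ \sum_{\Nm(\fe\ff)\le Q}\frac{\mu(\fe)\chi_{a_0}(\fe)\xi(\fe)}{\Nm(\fe\ff)}\,G_\xi(s_S)\,1_{\fe\ff\mid\fm}.
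\]
This remains true if $\fm$ is not integral, as both sides then vanish. The condition $\fe\ff\mid\fm$ depends only on $s$ modulo $\fe\ff\fg_K$. By \eqref{eq:E}, the normalized sum over $t_i$ thus equals an integral over $s$, up to $O((QZ)^{O(1)}P^{\eps-\eta})$. This integral is the same for $g$ and $\rho g$. We finish by summing over the other $t_j$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}
For (b) we may write $\rho$ as a product and treat the factors one at a time. A factor that affects only one $E_i$ with $h_i=0$ is dealt with by applying \eqref{eq:E} to $t_i$ and counting the other variables by Lemma~\ref{lem:upper} and \eqref{eq:lattice}. We may therefore assume that $\rho\ne1$, and that $\rho_i=1$ whenever $h_i=0$.

By \eqref{eq:replace}, $\theta_F^\flat(\rho g)-\theta^\flat_F(g)$ is negligible. In the case $T$, some block occurring in the equation is long. Hence $|\lambda|=\prod_i|\tau_i|^{h_i}\gg P^\eta$, and Lemma~\ref{lem:model} applies. In the case $N$, the element $\rho$ is a product of positive elements each of which affects only $K$ and one long $E_i$. We use Lemma~\ref{lem:model} if $h_i$ is odd, and Lemma~\ref{lem:even} if it is even.

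In the situation of (c), Lemma~\ref{lem:model} applies by Proposition~\ref{prop:torsor}(d), and \eqref{eq:replace} applies to every block. Lemma~\ref{lem:average} then shows that $\theta_F(g)-\int F$ is negligible. \qed

\part{Proof of Theorem~\ref{thm}}

\section{The height zeta function}

\subsection{Analytic continuation}
Let $C=\{u:\langle d_b,u\rangle\ge0\text{ for all }b\}$ be the dual of the effective cone. For $g\in\bT(\A)^1\exp u$ we have $|g_b|=e^{\langle d_b,u\rangle}$. Extending H\"older functions from the closed subset $Y$ to $W$, we may apply Proposition~\ref{prop:main} to $f_s$, with $\|f_s\|\ll1+|s|$ in vertical strips. By part (a), $\vartheta_s$ is supported in a fixed translate $u_0+C$.

Triangulate $C$, and let $\mathbf e_1,\dots,\mathbf e_r$ generate one of the simplicial cones. We write $\vartheta_s(w)$ for $\vartheta_s(u_0+\sum_jw_j\mathbf e_j)$ if $w\in\R_{\ge0}^r$, and we put $\vartheta_s(w)=0$ for other $w\in\R^r$. Up to the factor $|\det(\mathbf e_j)|e^{-\langle sL+K_X,u_0\rangle}$, the contribution of this cone to \eqref{eq:zeta} is
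\[
\mathcal J(s)=\int_{\R^r}\vartheta_s(w)e^{-z\cdot w}\dd w,\qquad
z_j=(s-a_L)\langle L,\mathbf e_j\rangle+\langle a_LL+K_X,\mathbf e_j\rangle.
\]
Here $\langle L,\mathbf e_j\rangle>0$ and $\langle a_LL+K_X,\mathbf e_j\rangle\ge0$. By Proposition~\ref{prop:torsor}(c), $-K_X$ is big. Hence $a_L>0$ and $\log P\asymp1+\|w\|$, and the integral converges absolutely for $\Re s>a_L$.

For $0<\ell\le1$ let $\Delta_j$ be the backward difference with step $\ell$ in $w_j$. We claim that, uniformly in $\ell$,
\begin{equation}\label{eq:difference}
\Delta_1\cdots\Delta_r\vartheta_s(w)\ll(1+|s|)e^{-\delta\|w\|}
\end{equation}
for some $\delta>0$. We may assume that $w\in\R_{\ge0}^r$ and that its largest coordinate $w_j$ is large. The left hand side is a signed sum of $2^{r-1}$ differences $\Delta_j\vartheta_s(w')$ with $w'=w+O(1)$. In each of them, either both arguments lie in $\R_{\ge0}^r$ or neither does. A block on which $\rho=\exp(-\ell\mathbf e_j)$ is nontrivial has $\langle d_b,\mathbf e_j\rangle>0$, so that
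\[
\log|g_b|\ge\langle d_b,\mathbf e_j\rangle w_j-O(1)\ge\eta\log P
\]
for a fixed $\eta>0$. Thus \eqref{eq:difference} follows from Proposition~\ref{prop:main}(b).

Now
\[
\prod_{j=1}^r(1-e^{-\ell z_j})\,\mathcal J(s)=\int_{\R_{\ge0}^r}\Delta_1\cdots\Delta_r\vartheta_s(w)e^{-z\cdot w}\dd w.
\]
The right hand side is holomorphic and $O(1+|s|)$ in a strip $a_L-\delta'<\Re s<a_L+1$ which does not depend on $\ell$. On the part of this strip where $|s|\le M$, we take $\ell\asymp1/M$ so small that $|\ell z_j|\le1$. Then $z_j/(1-e^{-\ell z_j})$ is holomorphic and $O(M)$. Hence $z_1\cdots z_r\mathcal J(s)$ extends holomorphically to the strip and is $O((1+|s|)^{r+1})$ there.

The face of $C$ orthogonal to $a_LL+K_X$ has dimension $b_L$. So at most $b_L$ of the $z_j$ vanish at $a_L$, and for at least one cone exactly $b_L$ of them do. After decreasing $\delta'$, the function $(s-a_L)^{b_L}\zeta_\Tm(s)$ is holomorphic and of polynomial growth in the strip.

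\subsection{The leading term}
Fix a real $s$, take $\ell=1$ and put $\vartheta^*=\Delta_1\cdots\Delta_r\vartheta_s$. Telescoping and \eqref{eq:difference} give
\[
\vartheta_s(w)=\sum_{n\in\Z_{\ge0}^r}\vartheta^*(w-n)=\sum_{n\in\Z^r}\vartheta^*(w-n)+o(1)\qquad(\min_jw_j\to\infty).
\]
The last sum is periodic in $w$, so it is the limit of $\vartheta_s(w+(l,\dots,l))$ as the integer $l$ tends to infinity. Since $\sum_j\mathbf e_j$ lies in the interior of $C$, Proposition~\ref{prop:main}(c) evaluates this limit. We conclude that $\vartheta_s$ is bounded and that
\begin{equation}\label{eq:limit}
\vartheta_s(w)\longrightarrow\vol([\bT]^1)\int f_s>0\qquad(\min_jw_j\to\infty).
\end{equation}

For real $s$ near $a_L$ we have $\vartheta_s=(1+O(s-a_L))\vartheta_{a_L}\ge0$. Hence $\mathcal J(s)\gg(z_1\cdots z_r)^{-1}$ as $s\downarrow a_L$, and the pole of $\zeta_\Tm$ has order exactly $b_L$.

If $L=-K_X$, then $a_L=1$ and $b_L=r$. By definition, $\int_Ce^{\langle K_X,u\rangle}\dd u=(r-1)!\,\alpha(X)$. Substitute $w\mapsto w/(s-1)$ in $\mathcal J(s)$. Dominated convergence, \eqref{eq:limit} and \eqref{eq:peyre} give
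\begin{equation}\label{eq:residue}
\lim_{s\downarrow1}(s-1)^r\sum_\Tm\zeta_\Tm(s)=(r-1)!\,\alpha(X)\beta(X)\int_{X(\A)^{\Br}}\Phi\dd\omega_H.
\end{equation}

\subsection{Conclusion}
We use the following Tauberian theorem \cite[Th\'eor\`eme~A.1]{CLT}. Suppose that a Dirichlet series with nonnegative coefficients converges for $\Re s>a>0$ and continues to $\Re s>a-\delta'$, with polynomial growth in vertical strips and with a single pole, at $a$, of order $b$ and leading coefficient $\Theta$. Then its summatory function is $B^a\mathscr P(\log B)+O(B^{a-\delta})$ for some $\delta>0$, where $\mathscr P$ has degree $b-1$ and leading coefficient $\Theta/(a(b-1)!)$.

We apply this to the finite nonempty sum $\sum_\Tm\zeta_\Tm$. With $\Phi=1$ we obtain (a), and \eqref{eq:residue} gives the constant in (b). The functions $\Phi$ span a dense subspace of $C(X(\A))$, so equidistribution follows as well.

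For (c) we may assume that we are in the case $N$ and that $U'(k)\ne\emptyset$. Normalizing $X$ in $U'$ and resolving equivariantly, we obtain a smooth projective spherical variety $X'$ of type $T$ with open orbit $U'$ and a morphism to $X$. The pullback $L'$ of $L$ is big and carries a H\"older metric. Since the ramification divisor is effective, $a_{L'}\le a_L$. Each point of $\Zm$ has exactly two preimages in $U'(k)$, so (c) follows from (a) for $X$ and for $X'$. \qed

\section{Application: threefolds}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $G$ be a Levi $k$-subgroup of the linear algebraic group $\Aut^\circ X$. Over $\bar k$, every connected reductive subgroup of $\Aut^\circ X$ is conjugate into $G$, so $X$ is spherical under $G$. By Theorem~\ref{thm} we may assume that $G$ has semisimple rank at least two. We claim that $\bar X$ is then toric, a quadric, or the variety of flags in $\PP^2$.

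Let $\mathbf P\subset G_{\bar k}$ be the stabilizer of the open Borel orbit. By the local structure theorem \cite[\S4]{Ti}, the rank of $\bar X$ is $3-\dim G/\mathbf P$, and $\mathbf P$ contains no simple factor of $G$ since the action is faithful. In rank zero, $\bar X$ is a flag variety, and the claim holds. Otherwise the rank is one, and $G/\mathbf P$ is $\PP^2$ or $\PP^1\times\PP^1$. If $\bar X$ is horospherical, its Cox ring is a polynomial ring over that of $G/\mathbf P$ \cite{Ga}, so $\bar X$ is toric. If not, $\bar X$ is the image of a wonderful threefold of rank one under a birational morphism. By \cite{Ah}, this threefold is $(\PP^1)^3$, $\PP^1\times\PP^2$, $\PP^3$ or a quadric. None of these has a nontrivial birational contraction, and the claim follows.

In each of the three cases there is a suitable group over $k$. If $\bar X$ is toric, we take a maximal $k$-torus of $G$. A quadric threefold has an equation $q_3(x)=q_2(y)$ with forms in three and two variables, and it is spherical under $\mathrm{SO}(q_3)\times\mathrm{SO}(q_2)$. A form of the flag variety with a rational point is the variety of Borel subgroups of a quasi-split group of type $A_2$. It is spherical under the $k$-subgroup generated by a maximal torus of a rational Borel subgroup and the root groups of the highest and the lowest root.
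\end{proof}

\begin{remark}\label{rem:source}
The counting functions $N_j(B)$ of the varieties $X_1,X_2,X_3$ in \cite{BBDG2} also omit the points with $x_{11}x_{12}x_{21}=0$, in the Cox coordinates used there.

On $X_1$, our set $\Zm$ is given by $x_{31}x_{32}=-\square$, and it contains the points of $U(\Q)$ with $x_{11}x_{12}=0$. For $x_{21}=0$, the height condition $\max(|x_{31}|,|x_{32}|)^3x_{33}^2\le B$ and the divisor bound leave $O(B^{2/3+\eps})$ points.

On $X_2$ and $X_3$, the set $\Zm$ is not removed in \cite{BBDG2}, so we use Theorem~\ref{thm}(c). The omitted part of $U$ is a finite union of orbits of a maximal torus of $G$. The toric case of the theorem applies to equivariant resolutions of their closures, and the exponents are at most $1$ because these orbits lie in $U$.

Hence $N_j(B)=B\mathscr P_j(\log B)+O(B^{1-\delta})$ for $j=1,2,3$, with certain polynomials $\mathscr P_j$.
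\end{remark}

\begin{thebibliography}{BBDG2}

\bibitem[Ah]{Ah} D. Ahiezer, \emph{Equivariant completions of homogeneous algebraic varieties by homogeneous divisors}, Ann. Global Anal. Geom. \textbf{1} (1983), 49--78.

\bibitem[ADHL]{ADHL} I. Arzhantsev, U. Derenthal, J. Hausen, A. Laface, \emph{Cox rings}, Cambridge University Press, 2015.

\bibitem[BM]{BM} V. Batyrev, Yu. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. \textbf{286} (1990), 27--43.

\bibitem[BT]{BT} V. Batyrev, Yu. Tschinkel, \emph{Manin's conjecture for toric varieties}, J. Algebraic Geom. \textbf{7} (1998), 15--53.

\bibitem[BB]{BB} V. Blomer, J. Br\"udern, \emph{Counting in hyperbolic spikes: the diophantine analysis of multihomogeneous diagonal equations}, J. reine angew. Math. \textbf{737} (2018), 255--300.

\bibitem[BBDG1]{BBDG1} V. Blomer, J. Br\"udern, U. Derenthal, G. Gagliardi, \emph{The Manin--Peyre conjecture for smooth spherical Fano varieties of semisimple rank one}, Forum Math. Sigma \textbf{12} (2024); arXiv:2004.09357.

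\bibitem[BBDG2]{BBDG2} V. Blomer, J. Br\"udern, U. Derenthal, G. Gagliardi, \emph{The Manin--Peyre conjecture for smooth spherical Fano threefolds}, Selecta Math. (N.S.) \textbf{30} (2024), no.~4; arXiv:2203.14841.

\bibitem[Bre]{Bre} R. de la Bret\`eche, \emph{Compter des points d'une vari\'et\'e torique}, J. Number Theory \textbf{87} (2001), 315--331.

\bibitem[Bri]{Bri} M. Brion, \emph{The total coordinate ring of a wonderful variety}, J. Algebra \textbf{313} (2007), 61--99.

\bibitem[CLT]{CLT} A. Chambert-Loir, Yu. Tschinkel, \emph{Fonctions z\^eta des hauteurs des espaces fibr\'es}, in: Rational points on algebraic varieties, Progr. Math. \textbf{199}, Birkh\"auser, 2001, 71--115.

\bibitem[COU]{COU} L. Clozel, H. Oh, E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001), 327--351.

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. \textbf{54} (1987), 375--492.

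\bibitem[DSP]{DSP} W. Duke, R. Schulze-Pillot, \emph{Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids}, Invent. Math. \textbf{99} (1990), 49--57.

\bibitem[Ga]{Ga} G. Gagliardi, \emph{The Cox ring of a spherical embedding}, J. Algebra \textbf{397} (2014), 548--569.

\bibitem[GJ]{GJ} S. Gelbart, H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978), 471--542.

\bibitem[JL]{JL} H. Jacquet, R. P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem[La]{La} E. Landau, \emph{Verallgemeinerung eines P\'olyaschen Satzes auf algebraische Zahlk\"orper}, Nachr. Ges. Wiss. G\"ottingen (1918), 478--488.

\bibitem[On]{Ono} T. Ono, \emph{On the Tamagawa number of algebraic tori}, Ann. of Math. (2) \textbf{78} (1963), 47--73.

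\bibitem[Pe1]{Pe1} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem[Pe2]{Pe2} E. Peyre, \emph{Terme principal de la fonction z\^eta des hauteurs et torseurs universels}, Ast\'erisque \textbf{251} (1998), 259--298.

\bibitem[Pe3]{Pe3} E. Peyre, \emph{Beyond heights: slopes and distribution of rational points}, in: Arakelov geometry and Diophantine applications, Lecture Notes in Math. \textbf{2276}, Springer, 2021, 215--279.

\bibitem[Sa]{Sa} P. Salberger, \emph{Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque \textbf{251} (1998), 91--258.

\bibitem[Sk]{Sk} A. Skorobogatov, \emph{Torsors and rational points}, Cambridge University Press, 2001.

\bibitem[TTT]{TTT} R. Takloo-Bighash, S. Tanimoto, Yu. Tschinkel, \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

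\bibitem[Ti]{Ti} D. Timashev, \emph{Homogeneous spaces and equivariant embeddings}, Springer, 2011.

\bibitem[We1]{We1} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

\bibitem[We2]{We2} A. Weil, \emph{Adeles and algebraic groups}, Progr. Math. \textbf{23}, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
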